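\documentclass[10pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ang}{\operatorname{ang}}

\def\bp#1{\left(#1\right)}
\def\br#1{\left\{#1\right\}}
\def\abs#1{\left|#1\right|}

\begin{document}
\title[Legendrians without Reeb chords]{Legendrians without Reeb chords in weakly fillable contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold's chord conjecture predicts that a closed Legendrian submanifold of a closed contact
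manifold has a Reeb chord for every choice of contact form. In dimension three this is a
theorem of Hutchings and Taubes. We show that the conjecture is false in every odd dimension
at least $45$, even among contact manifolds which are tight and weakly symplectically fillable.
We also show that every contact manifold of dimension at least $39$, the standard sphere
included, has a contact form and a closed Legendrian whose chords all have the same length.
The construction combines an arithmetic quotient of $SU(2,1)\times SU(2,1)$ with a closed exact
Lagrangian in the symplectization of a weakly fillable $5$-manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

Hofer proved in \cite{hofer} that a nonconstant finite-energy plane in the symplectization of a
closed contact manifold forces the Reeb flow to have a periodic orbit. His theorem applies to
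every contact form, however degenerate. The examples of Siefring \cite{siefring} show that in
this generality the plane need not single out an orbit, but the existence of an orbit is never
in doubt. Abbas \cite{abbas} developed a parallel theory for curves with boundary, in which the
place of periodic orbits is taken by \emph{Reeb chords}, that is, segments of Reeb trajectories
of positive length with both endpoints on a given Legendrian submanifold.

Behind these results lies the question of whether orbits and chords always exist. For periodic
orbits this is the Weinstein conjecture. For chords it is the chord conjecture, which Arnold
stated for the standard $3$-sphere in \cite{arnold} and whose general form reads as follows:
\emph{every closed Legendrian submanifold of a closed contact manifold has a Reeb chord for every
contact form.} Mohnke \cite{mohnke} proved it for boundaries of subcritical Stein manifolds, and
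Hutchings and Taubes \cite{ht1, ht2} proved it for all contact $3$-manifolds. Further cases in
higher dimensions have been settled by Floer theory, see for instance \cite{ritter} and the
recent papers \cite{brocic-cant, guo-zhou, rabah, shelukhin}.

Here we disprove the general conjecture. One might hope to confine such a failure to the
overtwisted manifolds, which obey an $h$-principle \cite{bem}, and to retain the conjecture for
tight ones. Our main theorem rules this out.

\begin{theorem}\label{t:main}
In every odd dimension at least $45$ there is a closed connected contact manifold $(Y,\xi)$
which is tight and weakly symplectically fillable, a contact form for $\xi$, and a closed
connected Legendrian submanifold $\Lambda\subset Y$ which has no Reeb chord.
\end{theorem}

The dynamical part of the construction can be placed in a Darboux ball. This gives a statement
about all contact manifolds, including those for which the chord conjecture is known. It may be
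compared with the infinitely many chords found in dimension three in \cite{cg-edtmair}.

\begin{theorem}\label{t:one-length}
Every cooriented contact manifold of dimension at least $39$ has a contact form and a closed
connected Legendrian submanifold such that the set of lengths of all Reeb chords consists of a
single number.
\end{theorem}

We have not tried to optimize the dimensions. We make no claim about the chord conjecture for
strongly fillable manifolds, or about the Weinstein conjecture.

The paper is organized as follows. Section \ref{s:background} collects what we need about weak
fillings and exact Lagrangians. In Section \ref{s:arithmetic} we construct a Reeb flow on an open
$19$-manifold $M$, and a two-parameter family of closed isotropic $8$-manifolds which stays in a
compact set for all time and never returns to itself. The parameter space $D$ is symplectic. As
a result, for any exact symplectic manifold $P$, a closed exact Lagrangian in $D\times P$ gives a
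Legendrian without chords in $M\times P$. Gromov's theorem \cite{gromov} excludes such a
Lagrangian when $P$ is a Liouville manifold, and this is the obstacle to obtaining a fillable
example. In Section \ref{s:lagrangian} we get around it by finding a closed exact Lagrangian in
the symplectization of a weakly fillable $5$-manifold $Y_{0}$. In Section \ref{s:large} we show
that arbitrarily large compact parts of $Y_{0}\times\C^{m}$ embed in closed weakly fillable
manifolds. The pieces are assembled in Section \ref{s:main-proof}. As in \cite{siefring}, the
contact form is prescribed only on a model region and is extended arbitrarily from there.

Throughout the paper $S^{1}=\R/2\pi\Z$ and $\R_{+}=(0,\infty)$. We write points of $\C$ as
$w=\sqrt{2I}\,e^{it}$, so that $I\,dt$ is the standard Liouville form, and we write
$\lambda_{0}=\sum I_{j}\,dt_{j}$ on $\C^{m}$. Contact structures are cooriented and contact
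embeddings preserve coorientations.

\section{Weak fillings and exact Lagrangians}\label{s:background}

Let $(Y^{2n+1},\xi=\ker\alpha)$ be a closed contact manifold. Following Massot, Niederkr\"uger,
and Wendl \cite{mnw}, a compact symplectic manifold $(W,\omega)$ with oriented boundary $Y$ is a
\emph{weak filling} if $\alpha\wedge d\alpha^{n}>0$ and
\begin{equation}\label{e:weak}
\alpha\wedge(\tau\,d\alpha+\omega|_{TY})^{n}>0\qquad\text{for all $\tau\ge0$.}
\end{equation}
The condition does not depend on the choice of $\alpha$. It is shown in \cite{mnw} that a contact
manifold with a semipositive weak filling has no plastikstufe contained in a ball, while every
overtwisted manifold has one by \cite{bem}. We use this in the following form.

\begin{theorem}[\cite{mnw, bem}]\label{t:tight}
A closed contact manifold is tight if it has a weak filling whose first Chern class vanishes on
$\pi_{2}$.
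\end{theorem}

The symplectization of $Y$ is $SY=\R_{+}\times Y$ with the Liouville form $\rho\alpha$. The group
$\R_{+}$ acts by scaling $\rho$, and contactomorphisms of $Y$ lift to diffeomorphisms of $SY$
which preserve the Liouville form. By a \emph{filling} of a closed Legendrian $\Lambda\subset Y$
we mean a properly embedded Lagrangian in $SY$ which agrees with $[1,\infty)\times\Lambda$ outside
of a compact set, and on which $\rho\alpha$ has a compactly supported primitive. A \emph{cap} is
defined in the same way using $(0,1]\times\Lambda$. Since Legendrian isotopies extend to contact
isotopies, the existence of a connected filling depends only on the Legendrian isotopy class.

We will build fillings from the following local model, which is a version of the standard
Lagrangian handles of \cite{ehk, dr}.

\begin{lemma}\label{l:handle}
Equip $\R^{2k+1}$ with the contact form $d\phi+x\cdot dy$. Let $\zeta:\R_{+}\times\R^{k}\to\R$ be
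a smooth function of $(\rho,y)$ which has $0$ as a regular value and satisfies
$\partial_{\rho}\zeta\ge0$. Then the formulas
\[
\phi=m^{3}+\tfrac32\rho\,m\,\partial_{\rho}\zeta,\qquad x=-\tfrac32m\,\partial_{y}\zeta
\]
define a Lagrangian embedding of $\br{(\rho,y,m):m^{2}=\zeta(\rho,y)}$ into the symplectization,
on which the Liouville form has the primitive $\frac32\rho^{2}m\,\partial_{\rho}\zeta$. Where
$\zeta$ is independent of $\rho$, the image is the cylinder over the Legendrian with front
$\phi=\pm\zeta^{3/2}$.
\end{lemma}

\begin{proof}
Since $2m\,dm=d\zeta$, we have $d(\rho m^{3})=\phi\,d\rho-\rho\,x\cdot dy$. Hence
$\rho(d\phi+x\cdot dy)=d(\rho\phi-\rho m^{3})$, which gives the primitive. Over a point
$(\rho,y)$ with $\zeta>0$ the two values of $\phi$ have opposite signs, so the map is injective.
It is an immersion along $m=0$ because $d\zeta\ne0$ there.
\end{proof}

Recall from \cite{murphy-loose} that a connected Legendrian surface in a contact $5$-manifold is
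\emph{loose} if it has a loose chart. This is a chart in which the surface is the product of a
standard zigzag arc in a box in $\R^{3}$ with the zero section in a rectangle in $T^{*}\R$, the
box being sufficiently small compared to the rectangle. The Lagrangian projection of the standard
zigzag is an arc with a single curl. We need the following special case of a theorem of
Eliashberg and Murphy.\footnote{In dimension six their theorem asks that the complement of the
immersed Lagrangian have infinite Gromov width. This holds here because the complement contains
$(\rho_{0},\infty)\times Y$ for some $\rho_{0}$.}

\begin{theorem}[{\cite[Theorem 2.3]{em-caps}}]\label{t:caps}
Let $Y$ be a closed simply connected contact $5$-manifold, and let $\Lambda\subset Y$ be a closed
Legendrian with a component which is loose in the complement of the other components. If
$\Lambda$ has a connected, self-transverse immersed cap with an even number of double points,
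then it has a connected embedded cap.
\end{theorem}

\begin{lemma}\label{l:closing-up}
Let $Y$ be a closed simply connected contact $5$-manifold. If a Legendrian $\Lambda\subset Y$ has
a connected filling, and has a component which is loose in the complement of the others, then
$SY$ contains a closed connected exact Lagrangian.
\end{lemma}

\begin{proof}
Let $N$ be the filling and let $f:N\to SY$ be the restriction of $(\rho,y)\mapsto(1/\rho,y)$.
Using $\rho\,\partial_{\rho}$ and the Reeb vector field, identify $T(SY)$ with the pullback of
$\C\oplus\xi$ from $Y$. The inclusion of $TN$ followed by $-1\oplus\operatorname{id}_{\xi}$ is then
a Lagrangian monomorphism covering $f$, and it equals $df$ on the cylindrical end. We apply
Gromov's relative $h$-principle for Legendrian immersions \cite[Section 16.1]{em-book} in the
contactization $SY\times\R$ and project to $SY$. This gives an immersed cap of $\Lambda$, which
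we may take to be self-transverse.

The parity of the number of double points can be chosen freely. Indeed, the monomorphism can be
changed over a ball by any element of $\pi_{3}(U(3))$. The map
$\pi_{3}(U(3))\to\pi_{3}(SO(6)/SO(3))=\Z/2$ is onto, since $\pi_{3}(U(3))\to\pi_{3}(SO(6))$ is an
isomorphism. By Smale--Hirsch theory, the nontrivial element of $\Z/2$ acts on regular homotopy
classes by adding a Whitney kink, which has one double point.

Theorem \ref{t:caps} now gives an embedded cap. After scaling $N$ down by the $\R_{+}$-action, we
can join it to the cap along a common piece of cylinder. Both primitives vanish on that piece, so
the resulting closed Lagrangian is exact.
\end{proof}

\section{A family of isotropic submanifolds which never returns}\label{s:arithmetic}

In this section we construct the Reeb flow on which both of our theorems rest. Let
\[
D=\br{(\theta,c)}=(-\pi,\pi)\times(1,2),
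\]
equipped with the Liouville form $c\,d\theta$.

\begin{theorem}\label{t:arithmetic}
There are a closed $16$-manifold $M_{0}$, a closed box $\bar B\subset\R^{3}$ with interior $B$, a
contact form $\alpha$ on a neighborhood of $M_{0}\times\bar B$ in $M_{0}\times\R^{3}$, a closed
connected $8$-manifold $Q$, and an injective immersion
\[
\iota:Q\times D\times\R\to M:=M_{0}\times B
\]
with the following properties.
\begin{itemize}
\item The symplectic vector bundle $\ker\alpha$ is trivial.
\item We have $\iota^{*}\alpha=dt+c\,d\theta$, and the curves $t\mapsto\iota(q,\theta,c,t)$ are
Reeb trajectories.
\item For every compact $D'\subset D$, the set $\iota(Q\times D'\times\R)$ has compact closure
in $M$.
\end{itemize}
\end{theorem}

\begin{remark}
Injectivity will come from the absence of null vectors for a Hermitian form over a number field.
A related fact, the absence of unipotent elements in a cocompact lattice, is what makes the
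horocycle flow a Hamiltonian flow without periodic orbits; see \cite{ginzburg}. Lagrangian tori
which never return under a Hamiltonian diffeomorphism were found by Bro\'ci\'c and Shelukhin
\cite{brocic-shelukhin}. Their examples depend on irrational periods, which are not available for
Legendrians.
\end{remark}

Let $F$ be a totally real cubic number field and let $E=F(i)$. Extend the three real embeddings
of $F$ to embeddings $j_{1},j_{2},j_{3}:E\to\C$. Since $F$ is dense in $\R^{3}$, we can choose
$a_{1},a_{2}\in F$ so that $j_{\nu}(a_{l})$ is negative for $\nu=l$ and positive otherwise.
Consider the Hermitian form
\[
h(x,y)=a_{1}x_{1}\bar y_{1}+a_{2}x_{2}\bar y_{2}+x_{3}\bar y_{3}
\]
on $E^{3}$. Let $h_{\nu}$ be its image under $j_{\nu}$, and let $G_{\nu}=SU(h_{\nu})$, with Lie
algebra $\g_{\nu}$. The forms $h_{1}$ and $h_{2}$ have signature $(2,1)$ and $h_{3}$ is definite.
The vector $v_{0}=(1,0,0)$ is negative for $h_{1}$ and positive for $h_{2}$. Its stabilizers in
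$G_{1}$ and $G_{2}$ are therefore $H_{1}\cong SU(2)$ and $H_{2}\cong SU(1,1)$.

Let $\Gamma$ be the group of matrices in $SL_{3}(\mathcal{O}_{E})$ which preserve $h$ and are
congruent to the identity modulo $3$, and let $\Gamma_{0}\subset\Gamma$ be the stabilizer of
$v_{0}$. We embed $\Gamma$ in $G=G_{1}\times G_{2}$ by
$\gamma\mapsto(\gamma_{1},\gamma_{2})=(j_{1}\gamma,j_{2}\gamma)$. Because $G_{3}$ is compact, the
special unitary groups of $h$ and of $h|_{v_{0}^{\perp}}$ have no nontrivial unipotent elements
over $F$. By the theorem of Borel--Harish-Chandra and Mostow--Tamagawa \cite{bhc, mt}, $\Gamma$
is a cocompact lattice in $G$ and $\Gamma_{0}$ is a cocompact lattice in $H_{1}\times H_{2}$. We
set $M_{0}=\Gamma\backslash G$.

\begin{lemma}\label{l:null}
Let $\gamma\in\Gamma$. If some nonzero $h_{2}$-null vector in $\C^{3}$ is $h_{2}$-orthogonal to
both $v_{0}$ and $\gamma_{2}v_{0}$, then $\gamma\in\Gamma_{0}$.
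\end{lemma}

\begin{proof}
Suppose that $v_{0}$ and $\gamma v_{0}$ are linearly independent. Their orthogonal complement in
$E^{3}$ is spanned by some $x\ne0$, and the null vector must be a multiple of $j_{2}(x)$. Thus
$h(x,x)=0$, which is impossible since $h_{3}$ is definite.

Hence $\gamma v_{0}=uv_{0}$ for some $u\in1+3\mathcal{O}_{E}$ with $u\bar u=1$. All conjugates of
the algebraic integer $(u-1)/3$ have modulus at most $2/3$, so $u=1$.
\end{proof}

We next choose elements $\mu_{\nu}\in\g_{\nu}^{*}$ for $\nu=1,2$, which we also regard as
left-invariant $1$-forms. The coadjoint stabilizer of $\mu_{\nu}$ in $\g_{\nu}$ is denoted by
$\z_{\nu}$.

For the first factor, let $X\in\g_{1}$ be the matrix which exchanges
$\abs{j_{1}(a_{1})}^{-1/2}v_{0}$ and $(0,0,1)$ and annihilates $(0,1,0)$. Set
$\mu_{1}(A)=\frac12\tr(AX)$, so that $\mu_{1}(X)=1$. Then $\z_{1}$ is the centralizer of $X$,
which has dimension $2$ because $X$ has distinct eigenvalues. Let $Q_{1}\cong U(2)$ be the
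stabilizer in $G_{1}$ of the line $\C v_{0}$. Its Lie algebra consists of block diagonal
matrices, so $\mu_{1}$ vanishes on $TQ_{1}$. We note that $\exp(tX)\in Q_{1}$ only for $t=0$.

For the second factor, let $v=j_{2}(a_{1})^{-1/2}v_{0}$, choose a nonzero null vector
$e\in v^{\perp}$, and let $z=v+e$. Then $h_{2}(z,z)=1$ and $h_{2}(z,e)=0$. We define
\[
\mu_{2}(A)=\im\bp{h_{2}(Az,z)-h_{2}(Ae,e)}
\]
and
\[
Q_{2}=\br{g\in G_{2}:g(z-ue)=v\text{ for some $u\in\C$ with $\abs{u}=1$}}.
\]
Let $T\in\g_{2}$ act as $i$ on $\C z$ and as $-i/2$ on $z^{\perp}$.

\begin{lemma}\label{l:second-factor}
The algebra $\z_{2}$ has dimension $2$ and contains $T$, and $\mu_{2}(T)=1$. The set $Q_{2}$ is a
connected $4$-dimensional submanifold of $G_{2}$, invariant under left multiplication by $H_{2}$,
and $H_{2}\backslash Q_{2}$ is a circle. The form $\mu_{2}$ vanishes on $TQ_{2}$, and
\begin{equation}\label{e:on-Q2}
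h_{2}(ge,v)=0\quad\text{and}\quad h_{2}(gz,v)=1\qquad\text{for all $g\in Q_{2}$.}
\end{equation}
\end{lemma}

\begin{proof}
We have $i\mu_{2}(A)=\tr(AN)$ for the self-adjoint operator $Nx=h_{2}(x,z)z-h_{2}(x,e)e$. Since
$\g_{2}$ is a real form of $\mathfrak{sl}_{3}(\C)$, it follows that $\z_{2}$ is a real form of the
centralizer of $N$ in $\mathfrak{sl}_{3}(\C)$. Now $N$ fixes $z$ and restricts to a nonzero
nilpotent operator on $z^{\perp}$. Thus $N$ commutes with $T$, and its minimal polynomial has
degree $3$, so its centralizer in $\mathfrak{sl}_{3}(\C)$ has dimension $2$. The identity
$\mu_{2}(T)=1$ is immediate.

The map $g\mapsto g^{-1}v$ is a principal $H_{2}$-bundle over the set of unit vectors, and $Q_{2}$
is the preimage of the embedded circle $\br{z-ue:\abs{u}=1}$. This proves the second sentence.
Equation \eqref{e:on-Q2} follows by substituting $v=g(z-ue)$.

Finally, as a left-invariant form,
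\[
\mu_{2}=\im\bp{h_{2}(d(gz),gz)-h_{2}(d(ge),ge)}.
\]
On $Q_{2}$ we have $gz=v+u\,ge$, where $v$ is constant and $ge$ is null and orthogonal to $v$.
Therefore
\[
h_{2}(d(gz),gz)=h_{2}(d(u\,ge),u\,ge)=h_{2}(d(ge),ge),
\]
and $\mu_{2}$ vanishes on $TQ_{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:arithmetic}]
Choose $\kappa_{1}\in\g_{1}^{*}$ which vanishes on $X$ but not on all of $\z_{1}$. Choose
$\kappa_{2}\in\g_{2}^{*}$ so that $\mu_{2}$ and $\kappa_{2}$ restrict to a basis of $\z_{2}^{*}$.
On $M_{0}\times\R^{3}$, with coordinates $(c,s_{1},s_{2})$ on $\R^{3}$, consider
\[
\alpha=\mu_{1}+c\mu_{2}+s_{1}\kappa_{1}+s_{2}\kappa_{2}.
\]
At a point with $c>0$ and $s_{1}=s_{2}=0$, a vector $(A,\dot c,\dot s_{1},\dot s_{2})$ lies in the
kernel of $d\alpha$ exactly when
\[
(\mu_{1}+c\mu_{2})([A,\cdot\,])=\dot c\,\mu_{2}+\dot s_{1}\kappa_{1}+\dot s_{2}\kappa_{2}
\qquad\text{and}\qquad
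\mu_{2}(A)=\kappa_{1}(A)=\kappa_{2}(A)=0.
\]
Restricting the first equation to $\z_{1}\oplus\z_{2}$ gives $\dot c=\dot s_{1}=\dot s_{2}=0$. It
then says that $A\in\z_{1}\oplus\z_{2}$, and the remaining equations give $A\in\R X$. Since
$\alpha(X)=1$, the form $\alpha$ is contact at these points, with Reeb vector field $X$. By
compactness it is contact near $M_{0}\times\bar B$, where $B=(1,2)\times(-\delta,\delta)^{2}$ and
$\delta$ is small. In a left-invariant frame $\alpha$ and $d\alpha$ depend only on the point of
the box, so $\ker\alpha$ is pulled back from a contractible space and is trivial.

Let $Q=\Gamma_{0}\backslash(Q_{1}\times Q_{2})$. This is compact, because $H_{1}\times H_{2}$ acts
on $Q_{1}\times Q_{2}$ with compact quotient and $\Gamma_{0}$ is cocompact in $H_{1}\times H_{2}$.
Define
\[
\iota([k,g],\theta,c,t)=\bp{\Gamma\cdot(k\exp(tX),\,g\exp(\theta T)),\,c,\,0,\,0}.
\]
Since $X\in\z_{1}$ and $T\in\z_{2}$, and since $\mu_{\nu}$ vanishes on $TQ_{\nu}$, we have
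$\iota^{*}\mu_{1}=dt$ and $\iota^{*}\mu_{2}=d\theta$. It follows that $\iota$ is an immersion and
that $\iota^{*}\alpha=dt+c\,d\theta$. The $t$-curves are integral curves of $X$, and the last
property in the theorem holds because $M_{0}$ is compact.

It remains to prove injectivity. Suppose that $\gamma\in\Gamma$ satisfies
\[
\gamma_{1}k\exp(tX)=k'\exp(t'X)\qquad\text{and}\qquad\gamma_{2}\,g\exp(\theta T)=g'\exp(\theta'T)
\]
with $k,k'\in Q_{1}$ and $g,g'\in Q_{2}$. As $e$ is an eigenvector of $T$, the null vectors
$\gamma_{2}ge$ and $g'e$ are proportional. By \eqref{e:on-Q2} the first is orthogonal to
$\gamma_{2}v$ and the second to $v$, so Lemma \ref{l:null} gives $\gamma\in\Gamma_{0}$. Hence
$\gamma_{1}k\in Q_{1}$, which forces $t=t'$. Also $\gamma_{2}g\in Q_{2}$. Applying the second
equation to $z$ and pairing with $v$, we obtain $e^{i\theta}=e^{i\theta'}$ from \eqref{e:on-Q2}.
Thus $\theta=\theta'$ and $[k,g]=[k',g']$.
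\end{proof}

\section{An exact Lagrangian over a weakly fillable manifold}\label{s:lagrangian}

Muller \cite{muller} and Murphy \cite{murphy-exact} found closed exact Lagrangians in
symplectizations of overtwisted manifolds. The goal of this section is to find one over a
manifold which is weakly fillable.

\begin{theorem}\label{t:lagrangian}
There is a closed connected contact $5$-manifold $Y_{0}$ which has a weak filling with vanishing
first Chern class, and whose symplectization contains a closed connected exact Lagrangian.
\end{theorem}

\begin{remark}
The manifold $Y_{0}$ is a model for the open book with page $T^{*}S^{2}$ whose monodromy is the
square of a left-handed Dehn twist, although we will not use this description. Open books of this
kind are studied in \cite{cdvk}. The weak filling comes from Seidel's observation \cite{seidel}
that the squared twist becomes trivial after a nonexact deformation of the symplectic form.
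Murphy and Siegel \cite{murphy-siegel} used the same observation to construct subflexible
manifolds. The way in which we find a loose Legendrian is inspired by the treatment of negative
stabilizations in \cite{cmp}.
\end{remark}

Let $\lambda$ be the canonical $1$-form on the cotangent bundle of the unit sphere $S^{2}$, and let
$r(v)=\abs{v}$. On $\br{r>0}$ the Hamiltonian flow $\sigma_{s}$ of $r$ is the unit speed geodesic
flow. It is $2\pi$-periodic, and the map $(v,s)\mapsto\sigma_{s}(v)$ pulls $\lambda$ back to
$\lambda+r\,ds$. We define $Y_{0}$ by gluing the two contact manifolds
\[
\bp{T^{*}S^{2}\times S^{1},\ \lambda+dt}\qquad\text{and}\qquad\bp{S^{*}S^{2}\times\C,\ \lambda+I\,dt}
\]
along $\br{r>0}$ and $\br{I>1}$ by the map
\begin{equation}\label{e:gluing}
(v,t)\mapsto\bp{\sigma_{-t}(v/r),\ I=1+1/r,\ t}.
\end{equation}
This map pulls $\lambda+I\,dt$ back to $(\lambda+dt)/r$, so $Y_{0}$ is a closed contact manifold.

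\begin{lemma}\label{l:weak-filling}
The manifold $Y_{0}$ is simply connected and has a weak filling with $c_{1}=0$.
\end{lemma}

\begin{proof}
Let $\omega_{\eta}$ be the sum of $d\lambda$ and $\eta$ times the pullback of the area form of
$S^{2}$. The action of $SO(3)$ on $(T^{*}S^{2},\omega_{\eta})$ has a moment map of norm
$r_{\eta}=\sqrt{r^{2}+\eta^{2}}$. Wherever $r_{\eta}\ne0$, this function generates a
$2\pi$-periodic Hamiltonian flow $\sigma^{\eta}_{s}$, namely rotation about the value of the moment
map. This flow depends smoothly on $\eta$, and $\sigma^{0}=\sigma$.

Choose a smooth function $g$ on $[0,\infty)$ so that $g(s)=1+s$ for $s\le1$, $g(2)=0$, and $g(s)/s$
has negative derivative. For $0<\abs{\eta}<1/4$ the set
\[
W_{\eta}=\br{I\le g(r_{\eta})}\subset\bp{T^{*}S^{2}\times\C,\ \omega_{\eta}+dI\wedge dt}
\]
is a compact domain with smooth boundary, and $\partial W_{\eta}$ is an $S^{3}$-bundle over
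$S^{2}$. Its first Chern class vanishes since $\omega_{\eta}$ is a deformation of $d\lambda$.

For all $\abs{\eta}<1/4$, including $\eta=0$, let $Y_{\eta}'$ be obtained by gluing
\[
\br{r_{\eta}<1}\times S^{1}\qquad\text{and}\qquad\br{I=g(r_{\eta}),\ r_{\eta}>1/2}\subset T^{*}S^{2}\times\C
\]
along $\br{1/2<r_{\eta}<1}$ by the map
$\Psi_{\eta}(v,t)=(\sigma^{\eta}_{-t}(v),\ I=1+r_{\eta},\ t)$. We have
\[
\Psi_{\eta}^{*}(\omega_{\eta}+dI\wedge dt)=\omega_{\eta}-dr_{\eta}\wedge dt+dr_{\eta}\wedge dt=\omega_{\eta}.
\]
Thus the $Y_{\eta}'$ form a smooth family of closed manifolds, carrying a smooth family of
$2$-forms $\varpi_{\eta}$. For $\eta\ne0$ the map $\Psi_{\eta}$ is defined on the whole first
piece, and identifies $(Y_{\eta}',\varpi_{\eta})$ with $\partial W_{\eta}$ and the restriction of
the symplectic form.

For $\eta=0$, the forms $\lambda+dt$ and $\lambda+I\,dt$ glue to a primitive $\alpha_{0}$ of
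$\varpi_{0}$. Along the second piece, the derivative of $I-g(r)$ along the Liouville vector field
is $g(r)-rg'(r)>0$. Hence $\alpha_{0}$ is a contact form, and the orientation it defines is the
limit of the boundary orientations of the $\partial W_{\eta}$. The identity on the first piece
and the map $(v,w)\mapsto(v/r,w/\sqrt{r})$ on the second give a contactomorphism from $Y_{0}'$ to
$Y_{0}$.

After trivializing the family, we have $\varpi_{\eta}\to d\alpha_{0}$ as $\eta\to0$. The forms
$(\tau\,d\alpha_{0}+\varpi_{\eta})/(\tau+1)$ then converge to $d\alpha_{0}$ uniformly in
$\tau\ge0$. So \eqref{e:weak} holds for $W_{\eta}$ when $\eta\ne0$ is small.
\end{proof}

By Lemma \ref{l:closing-up}, it now suffices to find a Legendrian link in $Y_{0}$ which has both a
connected filling and a loose component. Our links will be invariant under rotation of $S^{2}$
about its axis, and we first explain how to describe such links by curves in the plane.

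Let $S^{*}_{n}S^{2}$ be the circle of unit covectors at the north pole. The covectors
$\sigma_{\phi}(u)$ with $\phi\in S^{1}$ and $u\in S^{*}_{n}S^{2}$ form an embedded torus in
$S^{*}S^{2}$, on which $\lambda=d\phi$. A Legendrian curve $\ell$ in
\[
Z=\bp{S^{1}\times\C,\ d\phi+I\,dt}
\]
therefore gives a Legendrian surface $\br{(\sigma_{\phi}(u),w):(\phi,w)\in\ell,\ u\in S^{*}_{n}S^{2}}$
in $Y_{0}$, which we call its \emph{spin}. Suppose that an end of $\ell$ lies over a ray
$\br{t=t_{0}}$ and that $\phi+t_{0}=0$ on this end. By \eqref{e:gluing}, its spin is a punctured
disk in $T^{*}_{n}S^{2}\times\br{t_{0}}$, and so it has smooth closure. The same holds at the south
pole if $\phi+t_{0}=\pi$.

By a \emph{diagram} we mean a finite union of properly immersed lines in $\C$, with only
transverse double points, which outside of a compact set consists of distinct rays
$\br{t=\text{const}}$. Each end is required to carry a \emph{mark}, either $0$ or $\pi$. A diagram
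is \emph{admissible} if each of its lines satisfies
\begin{equation}\label{e:admissible}
\int I\,dt+t_{0}-t_{1}\equiv\epsilon_{0}-\epsilon_{1}\pmod{2\pi},
\end{equation}
where the line runs from an end with direction $t_{0}$ and mark $\epsilon_{0}$ to an end with
direction $t_{1}$ and mark $\epsilon_{1}$. This says exactly that the line has a Legendrian lift
to $Z$ on whose ends $\phi+t$ equals the mark. The closure of the spin of this lift is an immersed
Legendrian sphere in $Y_{0}$. The union of these spheres is the \emph{link} of the diagram. It is
embedded if and only if the two values of $\phi$ at each crossing are different.

For a region $\Omega\subset\C$ bounded by arcs whose ends are rays, let $\ang(\Omega)$ be the total
angle which $\Omega$ occupies at infinity. Define its \emph{weight} by
\[
b(\Omega)=\int_{\partial\Omega}I\,dt+\ang(\Omega)
=\operatorname{area}\bp{\Omega\cap\br{I\le R}}-(R-1)\ang(\Omega)\qquad\text{for large $R$.}
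\]
The weight is additive, it equals the area for bounded regions, and
\begin{equation}\label{e:total-weight}
b(\C)=2\pi.
\end{equation}
For an embedded line, \eqref{e:admissible} says that the weight of either side is congruent to
$\epsilon_{0}-\epsilon_{1}$. We will use two operations on diagrams.

\smallskip\noindent\emph{Adjusting weights.}
Let $\chi$ be a bump function supported in $(1,2)$ with integral $1$. Replacing an end
$\br{t=t_{0}}$ by the curve $t=t_{0}+aR^{-1}\chi(I/R)$ transfers weight $a$ from one adjacent region
to the other, and creates no crossings if $R$ is large. This can be done in compact families, with
$a$ depending smoothly on the parameter. Consequently, along any isotopy of diagrams, the weights
of the unbounded regions can be prescribed freely subject to \eqref{e:total-weight}. No change is
needed at times when they already have the prescribed values.

\smallskip\noindent\emph{Exchanging ends.}
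Consider a degenerate admissible diagram in which two ends with different marks merge. By this we
mean that they are graphs $t=t_{0}$ and $t=t_{0}+f(I)$, where $f\ge0$ vanishes for large $I$ and
$f'<0$ wherever $f>0$. On the common ray the two values of $\phi$ differ by $\pi$. So if the
diagram has no other double points, its link is embedded. Now replace $f$ by $f+\tau\chi$, where
$\chi$ is a cutoff function equal to $1$ near $\br{f=0}$, and restore \eqref{e:admissible} by a
change of size $O(\tau)$ elsewhere on the line. For small $\tau>0$ the two ends become disjoint,
and for small $\tau<0$ they cross exactly once. The links depend smoothly on $\tau$, so the links
of these two diagrams are Legendrian isotopic.

\begin{lemma}\label{l:saucers}
Let $\D$ be a diagram consisting of two disjoint embedded lines, one with both marks $\pi$ and the
other with both marks $0$. Suppose that the region bounded only by the first line, the middle
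region, and the region bounded only by the second line have weights $0$, $0$, and $2\pi$. Then the
link of $\D$ has a filling consisting of two disjoint disks.
\end{lemma}

\begin{proof}
Any two such diagrams are isotopic, and by adjusting weights their links are Legendrian isotopic.
So it is enough to exhibit one.

Let $q$ be normal coordinates at one of the poles, with dual coordinates $p$. Then
$\lambda+dt=d(t+p\cdot q)-q\cdot dp$, so Lemma \ref{l:handle} applies with $y=p$ and $x=-q$. Fix a
nonincreasing function $\zeta_{*}$ on $[0,\infty)$ which equals $1$ near $0$ and has a simple zero
at $1$. Fix a function $\chi(\rho)$ which equals $2$ for $\rho\le1$, equals $0$ for $\rho\ge2$, and
has negative derivative in between. Take $\zeta=\ep^{2}(\zeta_{*}(\abs{p}/\ep)-\chi(\rho))$. The
lemma gives a disk which fills a Legendrian sphere, and which lies over an arbitrarily small
neighborhood of the point $q=p=0$, $t=0$.

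With $f(r)=\ep^{3}\zeta_{*}(r/\ep)^{3/2}$, this sphere is given by
\[
q=\pm f'(r)\,p/r,\qquad t=\pm\bp{f(r)-rf'(r)},\qquad r=\abs{p}\le\ep.
\]
By \eqref{e:gluing}, it is the link of the line $I=1+1/r$, $t=\pm(f-rf')$, with both ends marked
according to the chosen pole. The line is embedded since $f-rf'>0$ for $r<\ep$. Along it we have
$(I-1)\,dt=-d(\pm f')$, and $f'$ vanishes at both ends. Hence its inner side
$\br{r<\ep,\ \abs{t}<f-rf'}$ has weight $0$.

Carry out this construction at the north pole, and again at the south pole with a much smaller
$\ep$. The disks are disjoint, and the southern line lies in the inner side of the northern one.
By additivity and \eqref{e:total-weight}, the weights are $0$, $0$, and $2\pi$.
\end{proof}

Next, let $\D_{d}$ denote a diagram consisting of two embedded lines which cross once, with the
following marks and weights. Label the regions $\Omega_{1},\Omega_{3},\Omega_{2},\Omega_{4}$ in
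counterclockwise order. The ends adjacent to $\Omega_{1}$ have mark $\pi$, the ends adjacent to
$\Omega_{2}$ have mark $0$, and
\begin{equation}\label{e:weights}
\bp{b(\Omega_{1}),\,b(\Omega_{2}),\,b(\Omega_{3}),\,b(\Omega_{4})}=(-d,\ 2\pi-d,\ d-\pi,\ d+\pi).
\end{equation}
Each line has one end of each mark and a side of weight $\pm\pi$, so $\D_{d}$ is admissible.
Following the lift along $\partial\Omega_{1}$ shows that the two values of $\phi$ at the crossing
differ by $\pm d$. By adjusting weights, we see that the links of all diagrams $\D_{d}$ with
$0<d<2\pi$ are embedded and Legendrian isotopic to one another.

\begin{lemma}\label{l:filled}
For $0<d<2\pi$, the link of $\D_{d}$ has a connected filling.
\end{lemma}

\begin{proof}
It suffices to treat one value of $d$. Write $w=x+iy$. After adding a function of $w$ to $\phi$,
the contact form on $Z$ becomes $d\phi+x\,dy$. For small $\ep$, let $\zeta_{0}(y)=y^{2}-\ep^{2}$ and
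consider the two Legendrian arcs with front
\begin{equation}\label{e:facing-cusps}
\phi=\pm\zeta_{0}(y)^{3/2},\qquad\ep\le\abs{y}\le3\ep.
\end{equation}
They project to two disjoint embedded arcs in the square $\abs{x},\abs{y}\le3\ep$, with vertices at
$(0,\pm\ep)$.

Complete these arcs, outside of the square, to a diagram with the shape and marks of Lemma
\ref{l:saucers}, in such a way that the segment joining the vertices lies in the middle region.
Call the two outer regions $\Omega_{1}$ and $\Omega_{2}$, where $\Omega_{1}$ is bounded by the line
with marks $\pi$. The segment cuts the middle region into two parts $\Omega_{3}$ and $\Omega_{4}$,
labeled in the cyclic order used above. Adjust the weights of these four regions to
$(0,2\pi,-\pi,\pi)$. The diagram now satisfies the hypotheses of Lemma \ref{l:saucers}.

The boundary of $\Omega_{3}$ joins ends with different marks and satisfies \eqref{e:admissible},
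and $x\,dy$ vanishes on the segment. So the lifts of the two lines have the same value of $\phi$ at
the two vertices. Over the square, the lift of the diagram is therefore given by
\eqref{e:facing-cusps}, up to a constant shift in $\phi$.

Choose a positive even function $\zeta_{1}\ge\zeta_{0}$ which equals $\zeta_{0}$ for
$\abs{y}\ge2\ep$, with $\zeta_{1}'(y)>0$ for $y>0$ and $\zeta_{1}''(0)>0$. We take it to be
$\ep^{2}$ times a fixed function of $y/\ep$. Let $\zeta=(1-\chi(\rho))\zeta_{0}+\chi(\rho)\zeta_{1}$,
where $\chi=0$ for $\rho\le1$, $\chi=1$ for $\rho\ge2$, and $\chi'>0$ in between. Lemma
\ref{l:handle} gives an embedded Lagrangian saddle on which $x=O(\ep^{2})$ and $\phi=O(\ep^{3})$.
It is cylindrical, with zero primitive, outside of $\br{1<\rho<2,\ \abs{y}<2\ep}$.

Spin this saddle and extend it by the cylinder over the rest of the link. Below it, attach the two
disks of Lemma \ref{l:saucers}, scaled down by the $\R_{+}$-action. We obtain a connected filling
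of the link of a new diagram, which inside the square consists of the two crossing arcs
$x=\pm(\zeta_{1}^{3/2})'(y)$.

It remains to compute the weights. Let $d=2\zeta_{1}(0)^{3/2}$, a small positive number. Inside
the square, each of $\Omega_{1}$ and $\Omega_{2}$ had area $2\zeta_{0}(3\ep)^{3/2}$, and now has
area
\[
\int_{0}^{3\ep}2(\zeta_{1}^{3/2})'\,dy=2\zeta_{0}(3\ep)^{3/2}-d.
\]
By symmetry, each of $\Omega_{3}$ and $\Omega_{4}$ has gained area $d$. The new weights are thus
given by \eqref{e:weights}.
\end{proof}

\begin{lemma}\label{l:loose}
For $0<d<2\pi$, the link of $\D_{d}$ has a component which is loose in the complement of the other
component.
\end{lemma}

\begin{proof}
We first remove the crossing. Form a degenerate diagram from $\D_{d}$ by collapsing $\Omega_{3}$,
so that the two edges which bound it merge into a common end. Give
$\Omega_{1},\Omega_{2},\Omega_{4}$ the weights $-\pi,\pi,2\pi$, and exchange the merged ends. The
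perturbation with a crossing is admissible and has weights close to $(-\pi,\pi,0,2\pi)$. It is
therefore a diagram $\D_{d'}$ with $d'$ close to $\pi$. The other perturbation consists of two
disjoint embedded lines, and its three regions have weights $-\pi$, $2\pi$, and $\pi$. Let $\Omega$
be the region of weight $\pi$. It is bounded by a single line $\ell$, whose ends have different
marks.

Now form a second degenerate diagram by merging the two ends of $\ell$, so that $\Omega$ becomes a
bounded region. We take this region to have area $\pi$, and we keep the other two weights.
Exchange the merged ends. The perturbation without a crossing has the same shape, marks, and
weights as the diagram of the previous paragraph, so it has an isotopic link. In the other
perturbation, $\ell$ has a single crossing, which cuts off an embedded loop enclosing area close
to $\pi$. The two values of $\phi$ at the crossing differ by this area.

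Choose a disk $\Delta\subset\C$ of area less than $2\pi$ which contains the loop and meets the
diagram in a single subarc of $\ell$. By an isotopy of $\C$ supported in $\Delta$, deform this
subarc into the projection of an arbitrarily small standard zigzag, joined to $\partial\Delta$ by
two embedded arcs. Maintain \eqref{e:admissible} by adjusting one of the ends of $\ell$. The area
enclosed by the loop stays in $(0,2\pi)$, so the links stay embedded.

Finally, the geodesic flow and the rotations about the axis generate a $2$-torus action on
$S^{*}S^{2}$ which preserves $\lambda$ and is free near the torus used in spinning. In suitable
coordinates near that torus we thus have $\lambda=d\phi+p_{\psi}\,d\psi$, where $\psi$ is the
rotation angle and $p_{\psi}$ is the angular momentum. This identifies an open subset of $Y_{0}$
with the product of $Z$ and a fixed neighborhood of the zero section in $T^{*}S^{1}$, and spinning
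becomes the product with the zero section. Once the zigzag is small enough, its spin contains a
loose chart which is disjoint from the rest of the link.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lagrangian}]
The weak filling is given by Lemma \ref{l:weak-filling}, which also shows that $Y_{0}$ is simply
connected. By Lemmas \ref{l:filled} and \ref{l:loose}, the link of $\D_{\pi}$ satisfies the
hypotheses of Lemma \ref{l:closing-up}.
\end{proof}

\begin{remark}
The twist in \eqref{e:gluing} enters the argument through \eqref{e:total-weight}. With the
untwisted gluing one obtains the boundary at infinity of $T^{*}S^{2}\times\C$, and the total weight
is $0$. The region $\Omega$ in Lemma \ref{l:loose} would then have weight $-\pi$, and could not be
closed up to a bounded region.
\end{remark}

\section{Large neighborhoods in weakly fillable manifolds}\label{s:large}

To make room for the flow of Section \ref{s:arithmetic}, we need to thicken $Y_{0}$ by a large
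symplectic factor without losing fillability. The next theorem does this for any weakly fillable
manifold. Its ingredients are known. Branched covers are used to enlarge neighborhoods of contact
submanifolds in \cite{np, gironella}, and weak fillings of products with surfaces appear in
\cite{mnw, gironella}. We include a proof of the statement that we need.

\begin{theorem}\label{t:large}
Let $(W,\omega)$ be a weak filling of $(Y,\ker\alpha)$, and let $C\subset Y\times\C^{m}$ be
compact. Then there are closed oriented surfaces $\Sigma_{1},\dots,\Sigma_{m}$ of positive genus
and a contact structure on $Y\times\Sigma_{1}\times\dots\times\Sigma_{m}$ such that
\begin{itemize}
\item it is weakly filled by $W\times\Sigma_{1}\times\dots\times\Sigma_{m}$ with a product
symplectic form, and
\item a neighborhood of $C$ in $(Y\times\C^{m},\ker(\alpha+\lambda_{0}))$ has a contact embedding
into it.
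\end{itemize}
\end{theorem}

\begin{proof}
By induction it suffices to treat $m=1$ and $C=Y\times\br{I\le R}$. Let $\dim Y=2n+1$. Bourgeois
\cite{bourgeois} proved that there are functions $f_{1},f_{2}$ on $Y$ for which
$\alpha+f_{1}\,dx_{1}+f_{2}\,dx_{2}$ is a contact form on $Y\times T^{2}$. We orient $T^{2}$ so that
this form is positive, and we scale the flat coordinates so that $T^{2}$ contains two disjoint
closed unit disks.

Center the coordinates at one of the disks, and let $(s,\vartheta)$ be polar coordinates. Let
$V_{j}$ be the contact vector field on $Y$ with $\alpha(V_{j})=f_{j}$. The map
$(y,x)\mapsto(\exp(-x_{1}V_{1}-x_{2}V_{2})(y),x)$ is a contactomorphism on each fiber, and it takes
radial lines to curves tangent to the contact structure. In this trivialization the contact
structure is therefore
\[
\ker\bp{\alpha+H(y,s,\vartheta)\,d\vartheta}
\]
for a function $H$ which tends to $0$ as $s\to0$. For $s>0$, a form of this type is a positive
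contact form exactly when $\partial_{s}H>0$. In particular $H>0$ at $s=1$.

Let $\Sigma\to T^{2}$ be a cyclic cover of degree $k$ which is totally ramified over the centers of
the two disks and unramified elsewhere. Pull back the contact structure and the trivializations.
Over each of the two disks upstairs we obtain the kernel of
$\alpha+kH(y,s^{k},k\vartheta)\,d\vartheta$. Take $k$ so large that $kH>R+1$ at $s=1$. We can then
replace the coefficient of $d\vartheta$ by a function which is unchanged near $s=1$, has positive
$s$-derivative for $s>0$, and equals $4(R+1)s^{2}$ for $s\le1/2$. The result is a contact structure
on $Y\times\Sigma$ which contains the required neighborhood of $C$. It induces $\ker\alpha$ on every
fiber, so it has a contact form $\beta$ which restricts to $\alpha$ on every fiber.

Let $\omega_{\Sigma}$ be an area form on $\Sigma$. For $K>0$ and $\tau\ge0$ we have
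\[
\beta\wedge(\tau\,d\beta+\omega+K\omega_{\Sigma})^{n+1}
=\beta\wedge(\tau\,d\beta+\omega)^{n+1}
+(n+1)K\,\alpha\wedge(\tau\,d\alpha+\omega)^{n}\wedge\omega_{\Sigma}.
\]
The second term on the right is positive for all $\tau\ge0$ by \eqref{e:weak}. The first is a
polynomial in $\tau$ with positive leading coefficient, so it is positive for all $\tau$ beyond
some $\tau_{0}$ which does not depend on $K$. For large $K$ the sum is also positive for
$\tau\in[0,\tau_{0}]$. Thus $(W\times\Sigma,\omega+K\omega_{\Sigma})$ is a weak filling.
\end{proof}

\section{Legendrians without Reeb chords}\label{s:main-proof}

We now prove Theorems \ref{t:main} and \ref{t:one-length}. Let $M$, $\alpha$, $Q$, $D$, and $\iota$
be as in Theorem \ref{t:arithmetic}. We begin with the relation between Lagrangians in
$D\times P$ and Legendrians in $M\times P$.

Let $(P,\lambda_{P})$ be an exact symplectic manifold. Then $\alpha+\lambda_{P}$ is a contact form
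on $M\times P$, whose Reeb flow is that of $\alpha$ on the first factor and is trivial on the
second. Let $L$ be a closed manifold and let $j=(j_{D},j_{P}):L\to D\times P$ be a Lagrangian
immersion with $j^{*}(c\,d\theta+\lambda_{P})=df$. Define
\[
\hat\jmath:Q\times L\to M\times P,\qquad\hat\jmath(q,l)=\bp{\iota(q,j_{D}(l),-f(l)),\ j_{P}(l)}.
\]

\begin{lemma}\label{l:lift}
Suppose that $(j,f)$ is injective. Then $\hat\jmath$ is a Legendrian embedding, and the Reeb
trajectories through its image stay in a compact subset of $M\times P$. The lengths of its Reeb
chords are exactly the positive numbers $f(l)-f(l')$ with $j(l)=j(l')$. In particular, there are
no chords if $j$ is an embedding.
\end{lemma}

\begin{proof}
Since $\iota^{*}\alpha=dt+c\,d\theta$, the map $\hat\jmath$ is an isotropic immersion. It is
Legendrian because $\dim(Q\times L)=9+\frac12\dim P$. The time $T$ Reeb flow takes
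$\hat\jmath(q,l)$ to $(\iota(q,j_{D}(l),T-f(l)),j_{P}(l))$, and these points stay in a compact set
by Theorem \ref{t:arithmetic}. As $\iota$ is injective, such a point equals $\hat\jmath(q',l')$ if
and only if $q=q'$, $j(l)=j(l')$, and $T=f(l)-f(l')$. The case $T=0$ shows that $\hat\jmath$ is
injective, and the case $T>0$ describes the chords.
\end{proof}

The compactness statement lets us transplant these Legendrians. Suppose that a neighborhood of the
compact set has a contact embedding into a contact manifold $(Y,\xi)$ of the same dimension. With a
cutoff function we can choose a contact form for $\xi$ which agrees with $\alpha+\lambda_{P}$ near
that set. The Reeb trajectories through the Legendrian, and hence its chords, are then the same in
$Y$ as in $M\times P$.

\begin{lemma}\label{l:darboux}
For each $N\ge19$ there is an open ball $U\subset\C^{N-9}$ about the origin and a contact embedding
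of $(M\times U,\ker(\alpha+\lambda_{0}))$ into the standard $\R^{2N+1}$.
\end{lemma}

\begin{proof}
Let $M'$ be the product of $M_{0}$ with an open box containing $\bar B$, on which $\alpha$ is still
a contact form with trivial kernel. By Whitney's theorem $M'$ embeds smoothly in $\R^{2N+1}$. Since
$\ker\alpha$ is trivial, this embedding is covered by an isocontact monomorphism. That monomorphism
is homotopic through monomorphisms to the differential of the embedding, because the manifold of
$19$-frames in $\R^{2N+1}$ is $19$-connected and $M'$ has the homotopy type of a $16$-manifold.
Gromov's $h$-principle for isocontact embeddings \cite[Theorem 12.3.1]{em-book} therefore gives a
contact embedding of $M'$ into $\R^{2N+1}$.

Its symplectic normal bundle is stably trivial and has complex rank $N-9\ge10$. Over a
$16$-dimensional complex such a bundle is trivial. The lemma now follows from the neighborhood
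theorem for contact submanifolds \cite[Section 2.5]{geiges}, applied near $M_{0}\times\bar B$.
\end{proof}

Recall that for $m\ge2$ every Darboux ball in a symplectic $2m$-manifold contains a Whitney sphere.
This is a Lagrangian immersion of $S^{m}$ whose only double point is the common image of the two
poles, and a primitive of the Liouville form on it takes different values at the poles.

\begin{proof}[Proof of Theorem \ref{t:one-length}]
Let the given manifold have dimension $2N+1\ge39$. Apply Lemma \ref{l:lift} with $P=U$ and with $j$
a Whitney sphere in $D\times U$. We obtain a Legendrian $Q\times S^{N-8}$ whose set of chord lengths
consists of one number. Every compact subset of $\R^{2N+1}$ can be shrunk into a Darboux ball by a
contact dilation. By Lemma \ref{l:darboux}, we can thus transplant the Legendrian into the given
manifold.
\end{proof}

For the main theorem we remove the double point of the Whitney sphere by taking its product with
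the Lagrangian of Section \ref{s:lagrangian}. The argument is a form of the Lagrangian suspension
trick in \cite{gromov}.

\begin{lemma}\label{l:suspension}
Suppose that a symplectization $SY_{0}$ contains a closed exact Lagrangian $L_{0}$. Let
$(V,\lambda_{V})$ be a nonempty exact symplectic manifold of dimension $2m\ge4$. Then
$S^{m}\times L_{0}$ has an exact Lagrangian embedding into $V\times SY_{0}$.
\end{lemma}

\begin{proof}
Extend a Whitney sphere in $V$ to a symplectic immersion $\Psi$ of a disk bundle in $T^{*}S^{m}$.
Since $S^{m}$ is simply connected, $\Psi^{*}\lambda_{V}$ differs from the canonical $1$-form by an
exact form. Let $f_{0}$ be a primitive of the Liouville form on $L_{0}$. Choose $a\in\R_{+}$ with
$a\cdot L_{0}\cap L_{0}=\emptyset$, and choose $\chi:S^{m}\to\R_{+}$ equal to $1$ near one pole and
to $a$ near the other. For $\ep>0$, consider the embedding
\[
S^{m}\times L_{0}\to T^{*}S^{m}\times SY_{0},\qquad
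(x,l)\mapsto\bp{\ep f_{0}(l)\,d\chi(x),\ \ep\chi(x)\cdot l}.
\]
It pulls the Liouville form back to $\ep f_{0}\,d\chi+\ep\chi\,df_{0}=\ep\,d(\chi f_{0})$. For small
$\ep$ we can compose it with $\Psi\times\operatorname{id}$, and we obtain an exact Lagrangian
immersion into $V\times SY_{0}$.

Suppose that two distinct points $(x,l)$ and $(x',l')$ have the same image. Then their images in
$T^{*}S^{m}$ are distinct and are identified by $\Psi$. Since $\Psi$ is locally injective, for small
$\ep$ this forces $x$ and $x'$ to lie near opposite poles. We may then assume that $\chi(x)=1$ and
$\chi(x')=a$, so that $l=a\cdot l'$. This contradicts the choice of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write the given dimension as $2N+7$ with $N\ge19$. Let $(Y_{0},\alpha_{0})$ and
$L_{0}\subset SY_{0}$ be given by Theorem \ref{t:lagrangian}, and let $U$ be given by Lemma
\ref{l:darboux}. Set
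\[
P=U\times SY_{0},\qquad\lambda_{P}=\lambda_{0}+\rho\alpha_{0}.
\]
Lemma \ref{l:suspension}, with $V=D\times U$, gives an exact Lagrangian embedding of
$S^{N-8}\times L_{0}$ into $D\times P$. By Lemma \ref{l:lift}, the manifold $M\times P$ contains a
closed connected Legendrian
\[
\Lambda\cong Q\times S^{N-8}\times L_{0}
\]
which has no Reeb chords, and whose Reeb trajectories stay in a compact set $C$.

We claim that $M\times P$ has a contact embedding into
$(Y_{0}\times\C^{N+1},\ker(\alpha_{0}+\lambda_{0}))$. Let $\Phi:M\times U\to\R^{2N+1}$ be the
embedding of Lemma \ref{l:darboux}, and write $\Phi^{*}(dz+x\cdot dy)=e^{u}(\alpha+\lambda_{0})$.
Applying $\Phi$ to the first factor and replacing $\rho$ by $e^{u}\rho$ gives a contact embedding
of $(M\times U)\times SY_{0}$ into
\[
\bp{\R^{2N+1}\times SY_{0},\ dz+x\cdot dy+\rho\alpha_{0}}.
\]
Dividing this form by $\rho$ gives $\alpha_{0}+p\cdot dq$, where $q=(z,y)$ and $p=(1/\rho,x/\rho)$.
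So the last manifold is an open subset of $Y_{0}\times T^{*}\R^{N+1}$. With complex coordinates
$p+iq$ we have $p\cdot dq=\lambda_{0}+d(p\cdot q/2)$, and the exact term is absorbed by applying the
Reeb flow of $\alpha_{0}$ for time $p\cdot q/2$. This proves the claim.

By Theorem \ref{t:large}, a neighborhood of $C$ therefore has a contact embedding into a closed
connected contact manifold
\[
Y=Y_{0}\times\Sigma_{1}\times\dots\times\Sigma_{N+1}
\]
of dimension $2N+7$. This manifold is weakly filled by
$W\times\Sigma_{1}\times\dots\times\Sigma_{N+1}$, where $W$ is the weak filling of $Y_{0}$. The
surfaces are aspherical and $c_{1}(W)=0$, so the first Chern class of this filling vanishes on
$\pi_{2}$. By Theorem \ref{t:tight}, $Y$ is tight. Choose a contact form on $Y$ which agrees with
$\alpha+\lambda_{P}$ near $C$. For this form, the Legendrian $\Lambda\subset Y$ has no Reeb chord.
\end{proof}

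\end{document}
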